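# Minimal annuli bounded by two circles: a proof by the second derivative test

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hauswirth proved that a compact embedded minimal annulus in $\mathbb H^2\times\mathbb R$, $\mathbb R^3$ or $\mathbb S^2\times\mathbb R$, bounded by two horizontal circles and of index at most one, is foliated by horizontal circles. We give a short elementary proof that does not need the index hypothesis. It applies the second derivative test to an angle defined by two points of the same level curve. The same computation, combined with estimates of Meeks and Rosenberg, gives a short proof of the Hauswirth–Kilian–Schmidt theorem on properly embedded minimal annuli in $\mathbb S^2\times\mathbb R$.

## 1. Introduction

Let $M$ be $\mathbb H^2$, $\mathbb R^2$ or $\mathbb S^2$, with curvature $c=-1$, $0$ or $1$. A *circle* in $M$ is a simple closed curve of constant geodesic curvature. In particular, the geodesics of $\mathbb S^2$ count as circles. Surfaces are smooth up to the boundary.

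**Theorem 1.** *Let $A\subset M\times\mathbb R$ be a compact embedded minimal annulus bounded by a circle in $M\times\{t_1\}$ and a circle in $M\times\{t_2\}$, where $t_1<t_2$. Then, for every $t\in[t_1,t_2]$, the annulus $A$ meets $M\times\{t\}$ transversally in a circle.*

### Previous results

For $M=\mathbb R^2$ this is a theorem of Shiffman [S]. The Main Theorem of Hauswirth [H] is Theorem 1 with the additional hypothesis that the Jacobi operator of $A$ has index at most one. His proof follows the method of Shiffman and Fang [F], and it is the only proof for all three spaces that I know of. It has four parts.

1. Derive the sinh-Gordon equation for the metric, and a formula for the curvature $k$ of the level curves.
2. Show that the *Shiffman function*, a multiple of the derivative of $k$ along the level curves, is a Jacobi field.
3. Apply the four-vertex theorem for simple closed curves in $M$ to each level curve.
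4. Count nodal domains and use Courant's theorem to show that a nonzero Shiffman function forces the index to be at least two.

Later, Hauswirth, Kilian and Schmidt [HKS] proved that every properly embedded minimal annulus without boundary in $\mathbb S^2\times\mathbb R$ is foliated by circles. They combine the estimates of Meeks and Rosenberg [MR] with finite-type theory, spectral curves and Whitham deformations.

### What is new

The proof of Theorem 1 uses none of the four parts above. Like [H], it starts from conformal coordinates and the harmonic map equation. It then needs one identity (Lemma 2) and the second derivative test. The whole proof is in Section 2.

The result is also stronger than Hauswirth's, since there is no index hypothesis. That hypothesis is a real restriction: the product of a great circle with a long interval has Jacobi operator $\Delta+1$ and arbitrarily large index. To my knowledge, Lemma 2, this proof, and the index-free statement in $\mathbb S^2\times\mathbb R$ are new.

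Sections 3 and 4 are complements and are not needed for Theorem 1. Section 3 deduces the theorem of [HKS] from Lemma 2 and [MR], without integrable systems. Section 4 proves a supplementary statement of [H] about surfaces $M$ that are not simply connected.

### Sources of ideas

The angle we use is a signed version of the *conformal angle* of Doyle and Schramm. It is the argument of the infinitesimal cross-ratio of Langevin and O'Hara [LO], who note that it vanishes identically only for circles. Lifting an angle to the space of chords is the device in Hopf's proof of the Umlaufsatz [Ho]. Maximum principles for two-point functions go back to Huisken, Andrews, Brendle and others; see the survey [B]. The height bound in Lemma 3 is known from comparison with catenoids, whose heights are computed in [NSST, Appendix]. We prove it directly.

## 2. Proof of Theorem 1

### 2.1. Coordinates

Put $\kappa=c/4$. We realize $M$ as $\{|w|<2\}$, $\mathbb C$ or $\mathbb C\cup\{\infty\}$, with metric
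$$
\mu^{-2}|dw|^2,\qquad \mu=1+\kappa|w|^2 .
$$
The orientation-preserving isometries are Möbius maps. The circles of $M$ are the round circles of the Riemann sphere that lie in $M$.

Translate $A$ so that $t_1=-h$ and $t_2=h$. Like every compact Riemannian annulus, $A$ is conformally a cylinder $(\mathbb R/P\mathbb Z)\times[-h,h]$ for some $P>0$. Call the coordinates $(x,y)$, with $y=h$ on the upper circle. Write $z=x+iy$ and $\Delta=\partial_x^2+\partial_y^2$.

A conformal minimal immersion is harmonic. The height is therefore a harmonic function with the same boundary values as $y$, so it equals $y$. Thus $A$ is parametrized by
$$
(x,y)\longmapsto (w(x,y),\,y),
$$
and $w$ satisfies the harmonic map equation
$$
w_{z\bar z}=\frac{2\kappa\bar w}{\mu}\,w_zw_{\bar z}. \tag{1}
$$
In particular, $A$ is transverse to the slices. Since $A$ is embedded, each level curve $x\mapsto w(x,y)$ is a regular simple closed curve.

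Conformality says that $w_x\perp w_y$ and $|w_x|^2=|w_y|^2+\mu^2$. Hence locally, where $w\ne\infty$, there are real functions $\omega,\psi$ such that
$$
w_x=\mu\cosh\omega\;e^{i\psi},\qquad w_y=i\mu\sinh\omega\;e^{i\psi}. \tag{2}
$$
Equivalently, $2w_z=\mu e^{\omega+i\psi}$ and $2w_{\bar z}=\mu e^{-\omega+i\psi}$. So $\psi=\operatorname{Im}\log w_z$ and $4w_zw_{\bar z}=\mu^2e^{2i\psi}$.

Using (1) twice, together with $(\bar w/\mu)_z=(\overline{w_{\bar z}}-\kappa\bar w^2w_z)/\mu^2$, we get
$$
(\log w_z)_{z\bar z}=\Big(\frac{2\kappa\bar w}{\mu}\,w_{\bar z}\Big)_z
=\frac{2\kappa}{\mu^2}\Big(|w_{\bar z}|^2+\kappa\bar w^2w_zw_{\bar z}\Big).
$$
Equation (1) and the imaginary part of this identity give
$$
\Delta w=2\kappa\mu\,\bar w\,e^{2i\psi},\qquad
\Delta\psi=2\kappa^2\operatorname{Im}\big(\bar w^2e^{2i\psi}\big). \tag{3}
$$

### 2.2. The angle

Pairs of points at the same height are parametrized by
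$$
\Omega=\{(x_1,x_2,y)\in\mathbb R^3:\ 0\le x_2-x_1\le P,\ |y|\le h\}.
$$
A subscript $j\in\{1,2\}$ on $w$, $\omega$ or $\psi$ denotes evaluation at $(x_j,y)$. For $0<x_2-x_1<P$, put
$$
q=\frac{w_x(x_1,y)\,w_x(x_2,y)}{(w_2-w_1)^2}.
$$
Every Möbius map $\Phi$ satisfies $(\Phi(w_2)-\Phi(w_1))^2=\Phi'(w_1)\Phi'(w_2)(w_2-w_1)^2$. So $q$ does not change when $w$ is replaced by $\Phi\circ w$. This also defines $q$ when $w_1$ or $w_2$ is $\infty$. Since the level curves are regular and simple, $q$ is smooth, finite and nonzero.

The function $q/|q|$ extends continuously to $\Omega$ and equals $1$ on $\partial\Omega$:

* At the side $x_2=x_1$ we have $(x_2-x_1)^2q\to1$, by Taylor's formula. At the side $x_2=x_1+P$ we likewise have $(x_2-x_1-P)^2q\to1$.
* For $y=\pm h$, a Möbius map takes the level curve to $\mathbb R\cup\{\infty\}$. Then $w_x$ is real and has constant sign, so $q>0$.

The set $\Omega$ is convex and $\partial\Omega$ is connected. Hence there is a unique continuous function $\alpha:\Omega\to\mathbb R$ with
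$$
e^{i\alpha}=q/|q|,\qquad \alpha=0\ \text{ on }\partial\Omega .
$$
It is smooth in the interior. By uniqueness, it is invariant under translation by $(P,P,0)$. The quotient of $\Omega$ by this translation is compact.

**It suffices to prove that $\alpha\equiv0$.** Indeed, fix $y$, and fix $x_1$ with $w_1\neq\infty$. Then
$$
\frac{\partial}{\partial x_2}\,\frac{w_x(x_1,y)}{w_1-w_2}=q .
$$
If $q$ is real, the Möbius map $\zeta\mapsto w_x(x_1,y)/(w_1-\zeta)$ therefore sends the level curve into a line together with $\infty$. So the level curve is a circle.

### 2.3. The identity

For $\varepsilon=\pm1$ let
$$
\Delta_\varepsilon=(\partial_{x_1}+\varepsilon\,\partial_{x_2})^2+\partial_y^2 .
$$

**Lemma 2.** *At each interior point of $\Omega$, and for each $\varepsilon=\pm1$,*
$$
\Delta_\varepsilon\alpha=-\varepsilon V_\varepsilon\sin\alpha\qquad\text{for some }V_\varepsilon\ge c .
$$

*Proof.* Fix the point. Apply an orientation-preserving isometry of $M$ so that, at this point, $w_1=-a$ and $w_2=a$ with $a>0$. To do so, move the midpoint of a shortest geodesic between $w_1$ and $w_2$ to $0$, and rotate. This does not change $\alpha$.

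Near the point, up to a constant in $2\pi\mathbb Z$,
$$
\alpha=\psi_1+\psi_2-2\operatorname{Im}\log D,\qquad D=w_2-w_1 .
$$
Write $D'=(\partial_{x_1}+\varepsilon\partial_{x_2})D$. Then
$$
\Delta_\varepsilon\alpha=\Delta_\varepsilon(\psi_1+\psi_2)-2\operatorname{Im}\frac{\Delta_\varepsilon D}{D}+2\operatorname{Im}\frac{(D')^2+D_y^2}{D^2}. \tag{4}
$$

At the point itself, $D=2a$ and $e^{i\alpha}=e^{i(\psi_1+\psi_2)}$. Also $\mu=1+\kappa a^2$ at both $w_1$ and $w_2$. Put
$$
S=e^{2i\psi_1}+e^{2i\psi_2}=2\cos(\psi_1-\psi_2)\,e^{i\alpha}.
$$
On a function of $(x_j,y)$ alone, $\Delta_\varepsilon$ acts as $\Delta$. So (3) gives
$$
\Delta_\varepsilon(\psi_1+\psi_2)=2\kappa^2a^2\operatorname{Im}S,\qquad
\frac{\Delta_\varepsilon D}{D}=\kappa\mu S .
$$
By (2),
$$
D'=\mu\big(\varepsilon\cosh\omega_2\,e^{i\psi_2}-\cosh\omega_1\,e^{i\psi_1}\big),\qquad
D_y=i\mu\big(\sinh\omega_2\,e^{i\psi_2}-\sinh\omega_1\,e^{i\psi_1}\big),
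$$
and hence
$$
(D')^2+D_y^2=\mu^2\big(S-2\varepsilon\cosh(\omega_1-\varepsilon\omega_2)\,e^{i\alpha}\big).
$$

Substitute these expressions in (4). The coefficient of $\operatorname{Im}S$ is
$$
2\kappa^2a^2-2\kappa\mu+\frac{\mu^2}{2a^2}=\frac{(\mu-2\kappa a^2)^2}{2a^2}=\frac{(1-\kappa a^2)^2}{2a^2}.
$$
Therefore $\Delta_\varepsilon\alpha=-\varepsilon V_\varepsilon\sin\alpha$, where
$$
V_\varepsilon=\frac{(1+\kappa a^2)^2\cosh(\omega_1-\varepsilon\omega_2)-\varepsilon(1-\kappa a^2)^2\cos(\psi_1-\psi_2)}{a^2}. \tag{5}
$$
Since $\cosh\ge1\ge|\cos|$,
$$
V_\varepsilon\ge\frac{(1+\kappa a^2)^2-(1-\kappa a^2)^2}{a^2}=4\kappa=c .\qquad\square
$$

### 2.4. The second derivative test

The hyperbolic case needs a height bound.

**Lemma 3.** *If $c=-1$, then $h<\pi/2$.*

*Proof.* Let $r(x,y)$ be the distance from $w(x,y)$ to a fixed point of $\mathbb H^2$ outside the image of $w$. The distance function has Hessian $\coth r\,(g_{\mathbb H^2}-dr^2)$, and $w$ is harmonic. So (2) gives
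$$
\Delta r=\coth r\,\big(\cosh^2\omega-r_x^2+\sinh^2\omega-r_y^2\big),\qquad r_y^2\le\sinh^2\omega .
$$
Hence $\Delta r>\cosh^2\omega\ge1+r_y^2$ wherever $r_x=0$.

If $h\ge\pi/2$, then $r+\log\cos y$ attains a maximum on $|y|<\pi/2$. At that point $r_x=0$, $r_y=\tan y$, and $\Delta r\le\sec^2y=1+r_y^2$. This is a contradiction. $\square$

*Proof of Theorem 1.* Choose $\lambda>0$ with $\lambda h<\pi/2$ and $c\ge-\lambda^2$. If $c\ge0$, any small $\lambda$ will do. If $c=-1$, take $\lambda=1$ and use Lemma 3.

Suppose that $\alpha\not\equiv0$, and choose $u=\pm\alpha$ so that $u$ is positive somewhere. Then $u/\cos\lambda y$ attains a positive maximum $m$ at an interior point of $\Omega$. At that point $u-m\cos\lambda y$ attains its maximum value $0$. So there
$$
\Delta_\varepsilon u\le-\lambda^2u\qquad\text{for both }\varepsilon=\pm1 .
$$
Choose $\varepsilon$ so that $-\varepsilon\sin u=|\sin u|$ at this point. The identity of Lemma 2 is odd in $\alpha$, so it also holds for $u$. Since $u>0$, it gives
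$$
\Delta_\varepsilon u=V_\varepsilon|\sin u|\ge-\lambda^2|\sin u|>-\lambda^2u .
$$
This is a contradiction. Hence $\alpha\equiv0$, and every level curve is a circle by §2.2. $\blacksquare$

*Remark.* Near the side $x_1=x_2$, the angle $\alpha$ has leading term $\frac16k_s\,(s_2-s_1)^2$, where $s$ is arclength along the level curve (compare [LO]). So $\alpha$ is a two-point version of the Shiffman function. Using two points provides the second operator $\Delta_{-1}$, which moves them in opposite directions and has a favourable sign. This is what replaces the index hypothesis.

## 3. Complement: properly embedded annuli in $\mathbb S^2\times\mathbb R$

**Theorem 4** (Hauswirth–Kilian–Schmidt [HKS]). *A properly embedded minimal annulus $A\cong S^1\times\mathbb R$ in $\mathbb S^2\times\mathbb R$ meets every horizontal slice in a circle.*

As in [HKS], we use the following result of Meeks and Rosenberg [MR, Theorems 1.1 and 7.1].

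> A properly embedded minimal surface of finite topology in $\mathbb S^2\times\mathbb R$ has bounded curvature. Moreover, there is a constant $C$ such that its area in $\mathbb S^2\times[-R,R]$ is at most $CR$ for all $R\ge1$.

By the Gauss equation, the second fundamental form is then bounded too.

*Proof of Theorem 4.*

**Step 1: the angle.** The height $t$ is proper and harmonic on $A$. By the maximum principle, it tends to $+\infty$ at one end and to $-\infty$ at the other. Write $A$ conformally as $(\mathbb R/P\mathbb Z)\times I$, with $I$ an open interval. The mean of $t$ over $x$ is affine in $y$ and unbounded at both ends, so $I=\mathbb R$. By Bôcher's theorem on positive harmonic functions in a punctured disc, $t$ differs from this mean by a bounded harmonic function, which must be constant. After an affine change of coordinates, $t=y$.

Define $\Omega$ and $q$ as before, now with $y\in\mathbb R$. Let $\alpha$ be the continuous argument of $q$ that vanishes on the side $x_2=x_1$. On the other side it equals a constant $b$. The map $\sigma(x_1,x_2,y)=(x_2,x_1+P,y)$ preserves $q$ and exchanges the two sides. So $\alpha\circ\sigma-\alpha$ is a constant equal to both $b$ and $-b$. Hence $b=0$, and $\alpha$ is periodic as before. Lemma 2 is local, so it still applies.

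**Step 2: convexity.** By Lemma 2,
$$
(V_{1}\Delta_{-1}+V_{-1}\Delta_{1})\,\alpha=0 .
$$
By (5), the coefficients $V_{\pm1}$ are at least $1$ and are locally bounded in the interior of $\Omega$. So this operator is locally uniformly elliptic, and it satisfies Hopf's strong maximum principle [GT, Theorem 3.5]. It also annihilates affine functions of $y$.

Let $u=\pm\alpha$, and put $m(y)=\max_{x_1,x_2}u\ge0$. Comparing $u$ with affine functions of $y$ on compact slabs shows that $m$ is convex.

Suppose that $m$ is bounded along some sequence $y\to+\infty$ and along some sequence $y\to-\infty$. Then $m$ is constant. If this constant were positive, $u$ would have an interior maximum and would be a positive constant. That is impossible, since $u$ vanishes on the sides. Hence $u\le0$ for both choices of sign, so $\alpha\equiv0$ and the level curves are circles. It remains to find the two sequences.

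**Step 3: total curvature.** Let $\tau(y)=\int\sqrt{1+k^2}\,ds$ be the total curvature of the level curve, viewed in $\mathbb S^2\subset\mathbb R^3$. The normal curvature of $A$ along this curve is $\pm k/\cosh\omega$, so $|k|\le C_1\cosh\omega$ for some constant $C_1$. Since $ds=\cosh\omega\,dx$,
$$
\int_{-R}^R\tau\,dy\le(1+C_1)\int_{-R}^R\!\int_0^P\cosh^2\omega\,dx\,dy\le(1+C_1)\,CR .
$$
So $\tau$ is bounded along sequences tending to $+\infty$ and to $-\infty$. The next step therefore completes the proof.

**Step 4: $|\alpha|\le3\tau$.** Fix $x_1$ and $y$. Parametrize the level curve by arclength as $\gamma(s)\in\mathbb R^3$, starting from the point $p$ that corresponds to $x_1$. Put $T=\gamma'$ and $e=(\gamma-p)/|\gamma-p|$. Let $d$ be the spherical distance from $p$ to $\gamma(s)$. Let $\beta$ be the angle between $T$ and a great circle through these two points.

For a given $s$, rotate the sphere so that $w_2=0$. Then $|w_1|=2\tan(d/2)\ge|\gamma-p|$. Differentiating $\log q$ gives
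$$
|\alpha_s|=\Big|\operatorname{Im}\Big(\frac{w_{ss}}{w_s}+\frac{2w_s}{w_1}\Big)\Big|
\le|k|+\frac{2|\sin\beta|}{|\gamma-p|},
$$
where $1/w_1=0$ if $d=\pi$.

Now $e'=T^\perp/|\gamma-p|$, where $T^\perp$ is the component of $T$ orthogonal to $e$. Since $e$ lies in the plane of the great circle, $|T^\perp|\ge|\sin\beta|$. Hence
$$
|\alpha_s|\le|T'|+2|e'| .
$$

The formula for $e'$ also shows that $e$ moves directly towards $T$ on the unit sphere. So the angle $\vartheta\in[0,\pi]$ between them, which is locally Lipschitz, satisfies $\vartheta'\le|T'|-|e'|$ almost everywhere. Since $\vartheta(0^+)=0$, we obtain $\int|e'|\le\int|T'|=\tau$. (This is the known bound on the length of a radial projection; see [EWW].) Integrating $\alpha_s$ from $s=0$ gives $|\alpha|\le3\tau$. $\blacksquare$

## 4. Complement: surfaces $M$ that are not simply connected

Theorem 3 of [H] adds the following statement to the Main Theorem.

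**Proposition 5.** *Let $M$ be any complete surface of constant curvature. Let $A\subset M\times\mathbb R$ be a compact embedded minimal annulus of index zero, bounded by curves of constant curvature in two different slices. Then every level curve of $A$ has constant curvature.*

*Proof.* As in §2.1, $A$ is transverse to the slices. Let $g$ be the deck transformation of the universal cover $\widetilde M$ defined by a level curve. If $g$ has finite order, each component of the preimage of $A$ in $\widetilde M\times\mathbb R$ is a compact embedded annulus. Theorem 1 then applies, after rescaling.

Otherwise $\widetilde M$ is flat or hyperbolic, and $g^2$ is the time-one map of a nowhere vanishing, $g$-invariant Killing field $K$. The orbits of $K$ are lines, horocycles or equidistant curves. They are the level sets of a function $\rho$ without critical points. A lifted boundary curve has constant curvature and contains infinitely many points of one orbit, so it lies in that orbit.

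The length $f$ of the component of $K$ normal to $A$ is therefore a function on $A$ that vanishes on $\partial A$. It is locally the absolute value of a Jacobi field, so the index form vanishes on $f$. Since the index is zero, $f$ minimizes the index form and hence solves the Jacobi equation.

On each lifted level curve $\rho$ is periodic, and $f$ vanishes where $\rho$ is largest. Since $f\ge0$, the strong maximum principle gives $f\equiv0$. So the lifted level curves are orbits of $K$, which have constant curvature. $\square$
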